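\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{assertion}{Assertion}
\newenvironment{proof}{\smallskip\noindent{\it Proof.}\hskip\labelsep}{\hfill$\Box$\par\medskip}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\esf{\mathbb{S}}
\def\wM{\widetilde{M}}
\def\oM{\overline{M}}
\def\X{{\cal X}}
\def\Im{\operatorname{Im}}
\def\dv{\operatorname{div}}

\begin{document}
\title{The classification of singly periodic minimal planar domains with two limit ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\sc Abstract.} {\footnotesize We prove that a properly embedded minimal surface of genus zero in $\R^2\times\esf^1$ with more than one limit end is the quotient of a Karcher--Meeks--Rosenberg example by the period at its ends. No second period, curvature bound or asymptotic behavior is assumed. This extends the classification of doubly periodic minimal tori with parallel ends by P\'erez, Rodr\'\i guez and Traizet. The main tool is a subharmonic function built from pairs of points at the same height.}

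\section{Introduction}
In 1988, Karcher~\cite{ka} found properly embedded doubly periodic minimal surfaces whose quotients are tori with four parallel Scherk-type ends, and soon afterwards Meeks and Rosenberg~\cite{mr89} reached some of them by another route. P\'erez, Rodr\'\i guez and Traizet~\cite{prt} placed these surfaces in a $3$-parameter family, the {\it standard examples} (also called KMR examples). They proved that every properly embedded doubly periodic minimal surface with genus one and parallel ends in the quotient belongs to this family.

If a standard example is divided only by the period vector $H$ at its ends, the result has genus zero in $\R^3/H=\R^2\times\esf^1$. It has two {\it limit ends}, that is, two nonisolated points in its space of ends. Accordingly, \cite{prt} regards its theorem as part of a larger problem: to classify the properly embedded minimal surfaces of genus zero in $\R^2\times\esf^1$. For finite topology this was done by P\'erez and Ros~\cite{pr} and by P\'erez and Traizet~\cite{pt}. For infinite topology, Rodr\'\i guez~\cite{ro} listed the surfaces with a doubly periodic lifting, and Mazet, Rodr\'\i guez and Traizet~\cite{mrt} constructed surfaces with one limit end and no second period. To our knowledge, surfaces with two limit ends have been classified only when a second period is assumed; see~\cite{ro} and the survey~\cite{pe}. We remove that assumption.

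\begin{theorem}\label{thm1}
Let $M\subset\R^3/H$ be a connected, properly embedded minimal surface with genus zero and more than one limit end. Then $M$ lifts to a standard example in $\R^3$, and $H$ is the period vector at its ends. In particular, the lifting of $M$ is doubly periodic.
\end{theorem}

\begin{remark}
Neither topological hypothesis can be dropped. The surfaces in~\cite{mrt} have genus zero and one limit end, and Mazet~\cite{ma} constructed a surface with genus one and two limit ends. We do not classify the genus zero surfaces with exactly one limit end, which is the case of the above problem that remains.
\end{remark}

Theorem~\ref{thm1} contains the theorem of~\cite{prt}, because the surfaces considered there have genus zero and two limit ends modulo $H$ (\cite{prt}, Proposition~1). We do not use that theorem, only the description of the standard examples. Our proof has three steps.
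\begin{itemize}
\item {\it Structure:} The simple ends of $M$ are parallel and of Scherk type. After a rotation they are horizontal, and each horizontal section of $M$ is a Jordan curve in the sphere obtained by adding two points to a horizontal cylinder. If all these curves are round circles, then $M$ is standard.
\item {\it Subharmonicity:} At each point of a section, we compare the osculating circle with the largest round disk that touches the section there from a fixed side. The discrepancy is a subharmonic function $u\geq0$ on a conformal cylinder, and it vanishes somewhere on every section.
\item {\it Estimates:} $u$ is uniformly bounded along a sequence of sections with heights tending to $\pm\infty$. Hence $u\equiv0$, and the sections are circles.
\end{itemize}
For doubly periodic surfaces $u$ is periodic, so the last step is immediate and one obtains a short new proof of the theorem in~\cite{prt}.

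The corresponding passage from periodic to arbitrary planar domains in $\R^3$ is due to Meeks, P\'erez and Ros~\cite{mpr98,mpr15}. They deform the surface along the Jacobi function of Shiffman~\cite{sh} by means of the KdV hierarchy. We share Shiffman's aim of proving that the sections are circles, but we use no deformation. The idea of applying the maximum principle to a touching ball comes from Andrews~\cite{an} and Brendle~\cite{br}, and the two-point quantity that we differentiate is the conformal angle of knot theory (see~\cite{lo}). The equation that it satisfies on a minimal surface, Lemma~\ref{lemid} below, appears to be new. The first step adapts barriers and superharmonic functions from~\cite{chm,ckmr}. The use of horizontal flux to exclude helicoidal limits goes back to~\cite{mpr98,mpr04,prt}.

Section~\ref{secprel} states the results that we quote. Section~\ref{secends} describes the ends and the conformal structure, and Section~\ref{secstd} recognizes the standard examples by their sections. The function $u$ is studied in Section~\ref{secsub} and estimated in Section~\ref{secest}. Section~\ref{secproof} completes the proof.

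\section{Preliminaries.}\label{secprel}
From now on $M$ satisfies the hypotheses of Theorem~\ref{thm1}, $\wM\subset\R^3$ is its preimage, and $H=(0,2\pi,0)$. By the strong halfspace theorem~\cite{hm}, $\wM$ is connected. Since $M$ is orientable, it divides $\R^3/H$ into two regions. We write $N$ for the unit normal, $A$ for the second fundamental form, and $\nabla,\Delta$ for the intrinsic gradient and Laplacian. A {\it linear function} will be a linear function of $(x_1,x_3)$. The {\it flux} along a closed curve is the integral of its unit conormal, and depends only on the homology class. We will use the following results.

\begin{description}
\item[(A)] (Meeks and Rosenberg~\cite{mr93,mr90}.) A properly embedded minimal annular end $B\subset\R^3/H$ with finite total curvature has a limit tangent plane $\Pi$. If $\Pi$ is parallel to $H$, then $B$ is of {\it Scherk type}: it is asymptotic to the product of a ray in the $(x_1,x_3)$-plane with $\esf^1$. Otherwise $B$ is of planar, catenoidal or helicoidal type. In that case the projection along $H$ makes a subend of $B$ a finite covering of the exterior of a disk in $\Pi$, and the height $h$ over $\Pi$ of each local sheet satisfies $|Dh|+r|D^2h|=O(1/r)$, where $r$ is the radial coordinate of $\Pi$. Two disjoint Scherk-type ends are at positive distance.

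\item[(B)] (Collin, Kusner, Meeks and Rosenberg~\cite{ckmr}.) On a connected, properly immersed minimal surface with nonempty boundary in a closed halfspace of $\R^3$, bounded harmonic functions are determined by their boundary values.

\item[(C)] (Meeks, P\'erez and Ros~\cite{mpr18}, Theorem~1.1, Proposition~4.20 and Remark~4.32; it is used in this way in~\cite{mprcy}.) If a complete embedded minimal surface of genus zero in $\R^3/H$ has injectivity radius zero, then suitable pieces of it, dilated by factors tending to infinity, converge to a catenoid, a Riemann minimal example or a parking garage structure with two columns. In each case the dilated pieces contain closed curves whose fluxes converge to a nonzero vector. In the last case these are the connection loops, which go from one column to the other and return on an adjacent sheet.

\item[(D)] (Colding and Minicozzi~\cite{cmcy}, Meeks and Rosenberg~\cite{mr05}.) There is $c>0$ such that a properly embedded minimal surface in $\R^3$ with injectivity radius at least $r_0$ meets each ball of radius $cr_0$ in disks. A complete, embedded, simply connected minimal surface in $\R^3$ is a plane or a helicoid.

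\item[(E)] (Colding and Minicozzi~\cite{cm4}, Theorem~0.1, and~\cite{cm1}, Theorem~0.3.) Consider embedded minimal disks with boundaries on spheres of radii $R_n\to\infty$ centered at the origin. If their curvatures blow up in a bounded set, then a subsequence converges, away from a Lipschitz curve, to a foliation of $\R^3$ by parallel planes. Moreover, given $\eta>0$ there are $k,\Lambda,\varepsilon>0$ with the following property. Put $r^2=x_1^2+x_2^2$. If one of the disks contains a $k$-valued graph over $\{s\leq r\leq s'\}$, where $\Lambda s<s'<R_n/\Lambda$, with gradient at most $\varepsilon$ and contained in $\{|x_3|\leq\varepsilon r\}$, then it contains a $2$-valued graph over $\{s\leq r\leq R_n/\Lambda\}$ with gradient at most $\eta$.

\item[(F)] (Kneser~\cite{kn}.) For a smooth Jordan curve in the sphere and either of its complementary domains, some osculating circle of the curve lies in the closure of that domain.
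\end{description}

\section{The ends and the conformal structure.}\label{secends}
We start with two criteria for the finiteness of the number of ends.

\begin{lemma}\label{lemwedge}
Let $E\subset\R^3/H$ be a properly embedded minimal surface with compact boundary. If two independent linear functions are bounded below on $E$, or if a nonzero linear function is bounded on $E$, then $E$ has finitely many ends.
\end{lemma}
\begin{proof}
In the first case, two independent positive combinations $l_1,l_2$ of the given functions are proper on $E$. They are harmonic, so $\int_{\{l_i=s\}}|\nabla l_i|$ is constant for large $s$, and $\int_{\{l_i\leq s\}}|\nabla l_i|^2=O(s)$. As $|\nabla l_1|^2+|\nabla l_2|^2$ is bounded away from zero, the area of $E$ within distance $R$ of the origin is $O(R)$. By the monotonicity formula in unit balls, each end contributes at least $cR$ for large $R$, with $c>0$ universal. Hence there are finitely many ends. The second case reduces to the first by cutting $E$ along a level set of an independent linear function.
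\end{proof}

\begin{lemma}\label{lemgraph}
Every end $B$ as in {\rm (A)} which is disjoint from $M$ is of Scherk type.
\end{lemma}
\begin{proof}
Suppose not. Let $P$ be the projection along $H$ onto $\Pi$, let $r=|P|$, and let $\xi$ be the signed distance to $\Pi$ in $\R^3$. The function $s=|\nabla\xi|$ is well defined on $M$. Where $r$ is large, put $v=\xi-h\circ P$, where $h$ is the sheet of the lifting of $B$ that one meets first on moving in the direction $-H$. Then $v$ is smooth, single valued and bounded on this part of $M$. Since $P$ is an isometry on planes parallel to $\Pi$, each function $\psi$ on $\Pi$ satisfies
\[
\Delta(\psi\circ P)=\Delta_\Pi\psi+O(s|D^2\psi|).
\]
Thus $\nabla v=\nabla\xi+O(r^{-1})$, $\Delta v=O(r^{-2})$, and
\[
\Delta\log r=O(sr^{-2}),\qquad \Delta r^{-1/2}=\big(\tfrac14+O(s)\big)r^{-5/2},\qquad \Delta(v^2/r)\geq s^2/r-O(r^{-3}).
\]
Hence the proper function $f=\log r-v^2/r-r^{-1/2}$ satisfies $\Delta f\leq-s^2/(2r)$ for large $r$. By the divergence theorem, the integrals $\int_{\{f=c\}}|\nabla f|$ are bounded as $c\to\infty$, and $s^2/r$ is integrable at infinity. On $M\cap\{R\leq r\leq2R\}$ we therefore have $\int|\nabla f|^2=O(1)$ and $\int s^2=O(R)$. Since $r^2|\nabla f|^2+Cs^2\geq\frac12$ for large $r$ and some constant $C$, this set has area $O(R^2)$.

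Any representative of an end of $M$ contains a point with $r=3R/2$ if $R$ is large. Lift this point to $\R^3$ and consider the component of $\wM$ through it in a ball of radius $cR$, with $c$ small and fixed. This component lies between consecutive sheets of the lifting of $B$, so it projects injectively to $M$. By monotonicity its area is at least $\pi c^2R^2$. Thus $M$ has finitely many ends, a contradiction.
\end{proof}

Let $\oM$ be the surface obtained by filling in the annular ends of $M$, and put $z=x_1+ix_2\in\C/2\pi i\Z$.

\begin{proposition}\label{propstructure}
After a rotation around the $x_2$-axis, the following statements hold.
\begin{description}
\item[{\it 1.}] $M$ has exactly two limit ends. Every other end is a horizontal Scherk-type end with period $\pm H$ and flux $\pm(2\pi,0,0)$.
\item[{\it 2.}] $\oM$ is conformally $\C/i\tau\Z$ for some $\tau>0$, with a coordinate $w=t+iy$ such that $x_3=t$.
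\item[{\it 3.}] $\zeta=e^z$ extends to a real analytic map $\oM\to\overline\C$, and for each $t$ the curve $y\mapsto\zeta(t,y)$ is an embedding of $\R/\tau\Z$.
\item[{\it 4.}] The Gauss map $g$ is meromorphic on $\oM$, and its zeros and poles are exactly the annular ends. Writing $g=e^{\omega+i\theta}$ on $M$,
\begin{equation}\label{eqW}
z_t=-\sinh\omega\,e^{i\theta},\qquad z_y=-i\cosh\omega\,e^{i\theta},\qquad N=\frac{(e^{i\theta},\sinh\omega)}{\cosh\omega}.
\end{equation}
\end{description}
\end{proposition}
\begin{proof}
Let $\Gamma\subset M$ be a smooth simple closed curve that divides $M$ into closed domains $E,E'$, each with infinitely many ends.

\begin{assertion}\label{ashalf}
Some nonzero linear function is bounded below on $E$ and bounded above on $E'$.
\end{assertion}
Let $W_1,W_2$ be the closures of the two components of the complement of $M$. We use the usual barrier construction~\cite{my,chm}. Exhaust $E$ by compact domains, and for each of them minimize area in $W_i$ among the mod 2 chains that have the same boundary and are homologous to it. A subsequence converges to a properly embedded, two-sided, stable minimal surface $\Sigma_i\subset W_i$ with boundary $\Gamma$, such that $E$ and $\Sigma_i$ together bound a region $V_i\subset W_i$. Stable surfaces with compact boundary have finite total curvature~\cite{fc}, so neither $E$ nor $E'$ is stable. By the maximum principle $\Sigma_i\cap M=\Gamma$, and by the halfspace theorem $\Sigma_i$ has no component without boundary. The region $V_1\cup V_2$ shows that $\Sigma_1\cup\Sigma_2$ separates $E-\Gamma$ from $E'-\Gamma$. The surfaces $\Sigma_i$ have finitely many ends, all of Scherk type by Lemma~\ref{lemgraph}.

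These ends divide the exterior of a large solid torus into finitely many regions, none of which meets both $E$ and $E'$. Each region is within bounded distance of the product of $\esf^1$ with a sector of the $(x_1,x_3)$-plane, and the angles of these sectors add up to $2\pi$. One region contains infinitely many ends of $E$, and another contains infinitely many ends of $E'$. By Lemma~\ref{lemwedge} both angles are at least $\pi$. So both equal $\pi$, and all other angles vanish. This proves Assertion~\ref{ashalf}.

\smallskip
By Lemma~\ref{lemwedge}, for each limit end there is at most one linear function of unit norm that is bounded below on a representative. Any two ends of a planar domain are separated by a simple closed curve. Thus Assertion~\ref{ashalf} shows that such a function exists, and that distinct limit ends have opposite functions. Hence there are exactly two limit ends, and after a rotation their functions are $\pm x_3$. All other ends are isolated, hence annular. Each can be placed on either side of $\Gamma$, so $x_3$ is bounded on it.

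On such an end the harmonic function $x_1$ tends to $\pm\infty$. So the end is conformally a punctured disk $\{0<|\xi|<1\}$, the function $x_3$ extends harmonically, and $x_1=\mp k\log|\xi|$ up to a harmonic function on the disk, for some $k>0$. The relation $\sum_j(\partial x_j)^2=0$ shows that $x_2$ is $k\arg\xi$ or $-k\arg\xi$, again up to a harmonic function. Then $k$ is an integer and a subend is a $k$-sheeted graph over a horizontal half-cylinder, so embeddedness gives $k=1$. This proves {\it 1}. It also shows that $g$ has a zero or pole at $\xi=0$, and that $\zeta$ extends there as a real analytic local diffeomorphism with value $\infty$ or $0$.

The Riemann surface $\oM$ is an annulus. By (B) applied to the liftings of $E$ and $E'$, both of its ends are punctures. The nonconstant harmonic function $x_3$ is bounded below near one puncture and above near the other, so it is a multiple of $\log|\cdot|$ on $\C^*$ plus a constant. This gives {\it 2}. As $x_3$ has no critical points, $g$ omits $0$ and $\infty$ on $M$, and (\ref{eqW}) is the Weierstrass representation with data $(g,dw)$. Finally, $y\mapsto\zeta(t,y)$ is an immersion. It is injective because $M$ is embedded and, by (A), two ends with the same value of $\zeta$ have different heights.
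\end{proof}

We will write $\sigma=|\nabla x_3|=1/\cosh\omega$. If $ds$ and $dS$ are the length and area elements of $M$, then
\begin{equation}\label{eqsigma}
|dw|=\sigma\,ds,\qquad \int_{M\cap\{t_1\leq x_3\leq t_2\}}\sigma^2\,dS=\tau(t_2-t_1).
\end{equation}
Let $F=(F_1,F_2,\tau)$ be the flux along a compact horizontal section. By item~{\it 1}, the number $F_2$ does not depend on the section, and the flux along any closed curve in $M$ lies in the discrete group $\Z F+\Z(2\pi,0,0)$.

\section{Standard examples.}\label{secstd}
We recall the description in Section~3 of~\cite{prt}. Given $c>1$, consider the torus $b^2=(a^2+c^2)(a^2+c^{-2})$. Up to congruence, the standard examples are the surfaces with Gauss map $\varphi(a)$ and height differential $\mu\,da/b$. Here $\mu\in\R^*$, and $\varphi$ is a rotation of the sphere that sends no branch value to $0$ or $\infty$. Imaginary values of $\mu$ give the conjugate surfaces, which are again standard (\cite{prt}, Lemma~1).

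\begin{proposition}\label{propcircles}
If all the curves $y\mapsto\zeta(t,y)$ are circles in $\overline\C$, then $\wM$ is a standard example.
\end{proposition}
\begin{proof}
A parametrized circle has real Schwarzian derivative. The Schwarzian of $\zeta=e^z$ with respect to $y$ is $(\log z_y)_{yy}-\frac12\big((\log z_y)_y\big)^2-\frac12z_y^2$. So (\ref{eqW}) gives
\begin{equation}\label{eqcircle}
\theta_{yy}-\tanh\omega\;\omega_y\theta_y+\tfrac12\cosh^2\omega\,\sin2\theta=0.
\end{equation}
Put $f=\omega+i\theta$, and denote derivatives in $w$ by primes. We have $\theta_{yy}=-\Im f''$, $2\omega_y\theta_y=-\Im f'^2$ and
\[
\cosh^2\omega\,\sin2\theta=\Im\sinh2f-\tfrac12\tanh\omega\,\Im\cosh2f.
\]
On a small disk where $f'\neq0$, regard $G=f'^2-\frac12\cosh2f$ as a holomorphic function of $f$, so that $dG/df=2f''-\sinh2f$. Then (\ref{eqcircle}) becomes $\partial_\omega\Im G=\tanh\omega\,\Im G$. Thus $\Im G=k(\theta)\cosh\omega$, and harmonicity forces $k_{\theta\theta}+k=0$. Therefore $G=\alpha g-\overline\alpha/g+\gamma$ for constants $\alpha\in\C$, $\gamma\in\R$. By analytic continuation, on all of $\oM$,
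\begin{equation}\label{eqODE}
g'^2=Q(g):=\tfrac14(g^4+1)+\alpha g^3+\gamma g^2-\overline\alpha g.
\end{equation}

Since $g^4\,\overline{Q(-1/\overline g)}=Q(g)$, the roots of $Q$ form two antipodal pairs. If the pairs coincided, $g$ would be a M\"obius transform of an exponential function of period $i\tau$, and $M$ would have finitely many ends. So the four roots are distinct, and they lie on a great circle. Choose a rotation $g=\varphi(a)$ in which they become $\pm ic^{\pm1}$. Then $dw^2=dg^2/Q(g)=\mu^2da^2/b^2$ for a constant $\mu$. The antipodal map commutes with $\varphi$, and it takes each of the quadratic differentials $dg^2/Q(g)$ and $da^2/b^2$ to its complex conjugate. Hence $\mu^2$ is real. Thus an open piece of $\wM$ has the Weierstrass data of a standard example, and the two complete surfaces coincide by analyticity.
\end{proof}

\section{A subharmonic function.}\label{secsub}
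Consider two points $(t,y)$ and $(t,\hat y)$ of $\oM$ at the same height. A hat will denote evaluation at the second point. Define
\[
\X(t,y,\hat y)=\frac{\zeta_y\,\hat\zeta_{\hat y}}{(\zeta-\hat\zeta)^2},\qquad \phi=\arg\X\in\R/2\pi\Z.
\]
These functions are symmetric in $y,\hat y$ and do not change if $\zeta$ is composed with a M\"obius transformation. By item~{\it 3} of Proposition~\ref{propstructure}, $\X$ is real analytic and nonzero for $y\neq\hat y$, even if one or both points are ends. Near the diagonal, $(y-\hat y)^2\X$ is real analytic and equals $1+O((y-\hat y)^2)$. So $\phi$ is real analytic on $\R\times(\R/\tau\Z)^2$, and both $\phi$ and $\phi_y$ vanish on the diagonal.

\begin{lemma}\label{lemid}
Let $L=\partial_t^2+(\partial_y-\partial_{\hat y})^2$. For $y\neq\hat y$,
\begin{equation}\label{eqSG}
L\phi=V\sin\phi,\qquad\mbox{where }\ V=2\,|N+\hat N|^2\,|\X|\geq0.
\end{equation}
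\end{lemma}
\begin{proof}
By continuity we may assume that neither point is an end. With $D=z-\hat z$,
\[
\X=\frac{z_y\hat z_{\hat y}}{4\sinh^2(D/2)},\qquad \phi=\pi+\theta+\hat\theta-2\Im\log\sinh(D/2).
\]
The functions $\theta$ and $z$ are harmonic, so $L\theta=L\hat\theta=LD=0$. Since $(\partial_y-\partial_{\hat y})D=z_y+\hat z_{\hat y}$, the chain rule gives
\[
L\phi=2\Im\frac{(z_t-\hat z_t)^2+(z_y+\hat z_{\hat y})^2}{4\sinh^2(D/2)}.
\]
By (\ref{eqW}), the numerator equals
\[
-2e^{i(\theta+\hat\theta)}\big(\cos(\theta-\hat\theta)+\sinh\omega\sinh\hat\omega+\cosh\omega\cosh\hat\omega\big)=2z_y\hat z_{\hat y}\big(1+\langle N,\hat N\rangle\big).
\]
Hence $L\phi=2|N+\hat N|^2\Im\X$, which is (\ref{eqSG}).
\end{proof}

We now define a continuous, nonnegative function on $\oM$ by
\[
u(t,y)=\max_{\hat y}\phi_y(t,y,\hat y).
\]

\begin{proposition}\label{propsub}
\begin{description}
\item[]
\item[{\it 1.}] $u$ is subharmonic on $\oM$.
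\item[{\it 2.}] $u$ has a zero at every height.
\item[{\it 3.}] If $u(t,\cdot)\equiv0$, then $\zeta(t,\cdot)$ parametrizes a circle.
\end{description}
\end{proposition}
\begin{proof}
Fix $(t_0,y_0)$. After a M\"obius transformation, we may assume that $\zeta(t_0,y_0+s)=1/s+O(s)$. Expanding in $s$ gives $\X=-\hat\zeta_{\hat y}\,(1+2s\hat\zeta+O(s^2))$. So for $\hat y\neq y_0$,
\begin{equation}\label{eqnormal}
\X(t_0,y_0,\hat y)=-\hat\zeta_{\hat y},\qquad \phi_y(t_0,y_0,\hat y)=2\Im\hat\zeta.
\end{equation}
In this picture the section is a simple curve that runs from $+\infty$ to $-\infty$ and is asymptotic to the real axis, which is its osculating circle at $y_0$. The number $u(t_0,y_0)$ is twice the supremum of the imaginary part along the curve. The complementary domain on the right-hand side of the curve is the one that contains all points with large imaginary part.

Suppose $u(t_0,y_0)>0$, and let $\hat y_0\neq y_0$ realize the maximum. The open halfplane above the point $\zeta(t_0,\hat y_0)$ misses the curve, so it lies in the right-hand domain. Hence the tangent vector at this point is real and negative, and (\ref{eqnormal}) gives $\phi(t_0,y_0,\hat y_0)=0$. The smooth function
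\[
v(t,y)=\phi_y(t,y,\hat y_0+y_0-y)
\]
satisfies $v\leq u$, with equality at $(t_0,y_0)$. Differentiating (\ref{eqSG}) in $y$, we get at that point
\[
v_{tt}+v_{yy}=L\phi_y=V_y\sin\phi+V\phi_y\cos\phi=Vu\geq0.
\]
At a zero of $u$ we take $v\equiv0$ instead. Thus at every point $u$ has a smooth lower support function with nonnegative Laplacian there, which proves {\it 1}.

If the osculating circle at $y_0$ lies in the closure of the right-hand domain, then in the above picture the curve lies in the closed lower halfplane, and $u(t_0,y_0)=0$. So {\it 2} follows from (F).

For fixed $t$, the degrees of $\phi$ in $y$ and in $\hat y$ are equal by symmetry. Their sum is the degree along the diagonal, which is zero. Hence $\int_0^\tau\phi_y\,dy=0$ for every $\hat y$. If $u(t,\cdot)\equiv0$, then $\phi_y\leq0$, and so $\phi_y\equiv0$. By (\ref{eqnormal}) the section is a circle.
\end{proof}

\section{Estimates at large heights.}\label{secest}
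The goal of this section is the following statement.

\begin{proposition}\label{propest}
There is a sequence $t_n\to+\infty$ such that the functions $|\phi_y(t_n,\cdot,\cdot)|$ are uniformly bounded.
\end{proposition}

\subsection{Helicoidal limits.}
For $p\in\wM$, let $\lambda(p)$ be the supremum of the numbers $r\leq1$ such that $|A|\leq1/r$ on the part of $\wM$ in the Euclidean ball $B(p,r)$. This function descends to $M$. Below, convergence to a helicoid means smooth convergence with multiplicity one on compact subsets of $\R^3$, after passing to a subsequence.

\begin{lemma}\label{lemhel}
\begin{description}
\item[]
\item[{\it (i)}] Let $q_n\in\wM$ and $r_n\in(0,1]$ satisfy $r_n|A|(q_n)\to\infty$. Then there are points $q_n'\in\wM\cap B(q_n,r_n)$ and numbers $\rho_n=o(r_n)$ such that $(\wM-q_n')/\rho_n$ converges to a vertical helicoid.
\item[{\it (ii)}] If $p_n\in\wM$ satisfy $\lambda(p_n)\to0$ and $\inf_n\sigma(p_n)>0$, then $(\wM-p_n)/\lambda(p_n)$ converges to a vertical helicoid.
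\end{description}
\end{lemma}
\begin{proof}
The fluxes of $M$ form a discrete set. By (C), $M$ has positive injectivity radius, and hence so does $\wM$.

Let $\Sigma_n$ be dilations of translates of $\wM$ by factors tending to infinity. Suppose that their curvatures are locally uniformly bounded, and that $|A|\geq1$ along a bounded sequence of points. A subsequence converges to a minimal lamination with a nonflat leaf $\Sigma$. The universal cover of $\Sigma$ is unstable, so the convergence to $\Sigma$ has multiplicity one. Since the injectivity radii of the $\Sigma_n$ tend to infinity, $\Sigma$ is simply connected. By (D) it is a helicoid. Any other leaf would be a plane or a helicoid, and would meet $\Sigma$. So $\Sigma$ is the whole limit. Its Gauss map omits the vertical directions by Hurwitz's theorem, so its axis is vertical.

To prove {\it (i)}, let $q_n'$ maximize $(r_n-|x-q_n|)\,|A|(x)$ on $\wM\cap B(q_n,r_n)$, put $\rho_n=1/|A|(q_n')$, and apply the last paragraph.

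For {\it (ii)}, let $\Sigma_n=(\wM-p_n)/\lambda(p_n)$. Then $|A|\leq1$ in the open unit ball and $|A|\geq1$ somewhere in the closed one. It suffices to show that the curvatures are locally uniformly bounded. Otherwise, by {\it (i)}, there is a bounded sequence of points of $\Sigma_n$ around which $\Sigma_n$ converges to a vertical helicoid on a scale tending to zero. By (D), these points lie on disks in $\Sigma_n$ with boundaries on spheres of diverging radii. By the first part of (E), these disks subconverge to a foliation by parallel planes. The helicoids supply the multivalued graphs required in the second part of (E) for every $\eta>0$, so the planes are horizontal. But $\Sigma_n$ contains a disk through the origin with fixed size, bounded curvature and slope bounded away from zero. For large $n$ it would cross the almost horizontal sheets transversely, contradicting embeddedness.
\end{proof}

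\subsection{The surface does not collapse at infinity.}

\begin{lemma}\label{lemnoncollapse}
There exist $\delta>0$ and points $p_n\in M$ such that $x_3(p_n)\to+\infty$, $\sigma(p_n)\geq\delta$ and $\lambda(p_n)\geq\delta$.
\end{lemma}
\begin{proof}
Suppose not. Then item {\it (ii)} of Lemma~\ref{lemhel} applies to every sequence of points with $x_3\to+\infty$ and $\sigma$ bounded away from zero. Let ${\cal C}=\{\omega=0\}$ be the set where the normal is horizontal. On a vertical helicoid this set is the axis, and $\omega$ vanishes transversely along it. Arguing with sequences and using (\ref{eqsigma}), we obtain two consequences.
\begin{enumerate}
\item For some $T$, the set ${\cal C}\cap\{t\geq T\}$ is a smooth curve whose tangent tends to the vertical as $t\to\infty$. It is closed in the cylinder $\oM$, so it consists of finitely many disjoint {\it axes} ${\cal C}_1,\dots,{\cal C}_m$. On ${\cal C}_j$ we have $y=y_j(t)$ and $z=z_j(t)$ for $t\geq T$, with $dy_j/dt\to0$ and $dz_j/dt\to0$.
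\item As $t\to\infty$, $\sigma$ tends to zero uniformly on the points whose distance to ${\cal C}$ in the metric $|dw|$ exceeds a fixed positive number.
\end{enumerate}
The number $m$ is even, because $\omega$ changes sign across each axis. If $m=0$, then $g$ or $1/g$ would be bounded for $t\geq T$ and would extend holomorphically to the puncture $t=+\infty$. Then $g$ would have finitely many zeros and poles there, which is impossible at a limit end. So $m\geq2$, and the axes cut $M\cap\{t\geq T\}$ into $m$ closed punctured strips.

\begin{assertion}\label{aspath}
Let $\Omega$ be one of the strips, ${\cal C}_i$ one of its two boundary axes, and ${\cal C}_j$ any axis. For $t$ large, the point $q_0\in{\cal C}_i$ at height $t$ can be joined to ${\cal C}_j$ by a path in $\Omega$ of length at most $4\operatorname{dist}(z_i(t),z_j(t))$.
\end{assertion}
For $q\in\Omega$, let $d(q)$ be the distance from $z(q)$ to $z_j(x_3(q))$ in $\C/2\pi i\Z$, and let $\ell(q)$ be the distance from $q_0$ to $q$ along paths in $\Omega$. The proper function $d+\ell/4$ attains its minimum at some $q\in\Omega$, and $\ell(q)\leq4d(q_0)$. Since $d(q_0)=o(t)$, we have $x_3(q)\geq t/2$ for large $t$. If $d(q)=0$, then $q\in{\cal C}_j$ by embeddedness and we are done. So suppose that $d(q)>0$ along a sequence of heights tending to infinity. We will decrease $d+\ell/4$.

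If $\sigma(q)\leq1/2$, then $q$ is interior to $\Omega$. Move from $q$ with unit speed, so that the horizontal projection heads for $z_j(x_3(q))$. The horizontal speed is at least $\sqrt3/2$ and the target moves with speed $o(1)$. So $d$ decreases at a rate greater than $1/4$, a contradiction.

Otherwise $\sigma(q)>1/2$ along a subsequence. After dilating by $1/\lambda(q)$ around $q$, the surface converges to a vertical helicoid, and $\Omega$ contains domains converging to one of the two closed halves bounded by its axis. Suppose first that $d(q)/\lambda(q)$ stays bounded. Then ${\cal C}_j$ converges to that axis. The almost straight horizontal arc from $q$ to ${\cal C}_j$ lies in $\Omega$ and has length at most $2d(q)$, so following it decreases $d+\ell/4$.

Suppose finally that $d(q)/\lambda(q)\to\infty$. We may assume that the direction from $q$ to the target converges. The half helicoid contains a horizontal ray that leaves the axis in the limit direction. Go from the origin to the axis, along the axis to this ray, and then a distance $K$ along the ray. This path has length at most $K+C$, with $C$ independent of $K$. The corresponding path in $\Omega$ changes $d+\ell/4$ by at most
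\[
\big(-K+C+\tfrac14(K+C)+o(1)\big)\lambda(q),
\]
which is negative if $K$ is large. This proves Assertion~\ref{aspath}.

\smallskip
By Assertion~\ref{aspath} each strip meets every axis, so $m=2$. From (\ref{eqW}),
\[
|\partial_tx_2+\operatorname{sign}(\omega)\,\partial_yx_1|\leq e^{-|\omega|}\leq1.
\]
Integrate this over a compact section at height $t>T$. The first term gives $F_2$, and $\omega$ changes sign exactly at the two axes. Hence
\[
2\,|\operatorname{Re}(z_1(t)-z_2(t))|\leq|F_2|+\tau.
\]
So $\operatorname{dist}(z_1(t),z_2(t))$ is bounded. By Assertion~\ref{aspath}, for all large $t$ each of the two strips is crossed by a path of uniformly bounded length that starts at height $t$.

At height $t$, one of the strips has width at least $\tau/2$ in the variable $y$. The path across it stays within bounded distance of this height, where $y_1$ and $y_2$ are almost constant. So it contains an arc along which $y$ changes by $\tau/4$ and whose $|dw|$-distance to ${\cal C}$ is at least $\tau/10$. On this arc $\sigma=o(1)$. Since $ds=|dw|/\sigma$, its length tends to infinity with $t$. This contradiction proves the Lemma.
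\end{proof}

\subsection{Area estimates and proof of Proposition~\ref{propest}.}
Let $p_n$ be given by Lemma~\ref{lemnoncollapse} and put $M_n=M-p_n$. After passing to a subsequence, $M_n$ contains disks through the origin that converge smoothly to a disk with nonhorizontal tangent plane there. Choose orthonormal horizontal coordinates $(a,b)$ with $\partial_b$ tangent to the limit disk at the origin. Choose $\rho>0$ small and then $h>0$ smaller, both independent of $n$, so that the disks cross the box
\[
{\cal Q}=\{|a|<\rho,\ |b|<\rho,\ |x_3|<h\}
\]
as graphs $D_n=\{a=f_n(b,x_3)\}$ with $|f_n|<\rho/2$. Let $\chi(x_3)$ and $\psi(b)$ be cutoff functions supported in $(-h,h)$ and $(-\rho,\rho)$, and equal to $1$ on $[-h/2,h/2]$ and $[-\rho/2,\rho/2]$. In what follows, $C$ denotes constants independent of $n$ and $R$.

Let $Y$ be a compactly supported Lipschitz vector field on the cylinder $\C/2\pi i\Z$, regarded as a horizontal field on $\R^3/H$. Its tangential divergence on $M_n$ differs from $\dv Y$ by at most $|DY|\sigma^2$. The first variation formula for $\chi^2Y$, together with (\ref{eqsigma}) and the Cauchy--Schwarz inequality, gives
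\begin{equation}\label{eqfv}
\left|\int_{M_n}\chi^2\dv Y\,dS\right|\leq C\sup|DY|+C\left(\int_{M_n}\chi^2|Y|^2\,dS\right)^{1/2}.
\end{equation}
The same inequality holds on any part of $M_n$ along whose boundary $\chi^2Y$ vanishes.

\smallskip
{\it Area near the disk.} Let $M_n^\pm=M_n\cap{\cal Q}\cap\{\pm(a-f_n)>0\}$. Since $M_n$ is properly embedded, the boundary of $M_n^\pm$ lies in $\partial{\cal Q}$, and it misses the face $a=\mp\rho$. So we can apply (\ref{eqfv}) on $M_n^\pm$ to $Y=\psi^2(a\mp\rho)\,\partial_a$. The integral $I=\int_{M_n^\pm}\chi^2\psi^2\,dS$ then satisfies $I\leq C+C\sqrt I$. As the area of $D_n$ is bounded,
\begin{equation}\label{eqlocal}
\int_{M_n\cap{\cal Q}}\chi^2\psi^2\,dS\leq C.
\end{equation}

{\it Area in the slab.} Fix a smooth field $Y_0$ on the cylinder that equals $\pm\partial_{x_1}$ for $\pm x_1\geq1$, with divergence supported in $\{|a|<\rho,\ |b|<\rho/2\}$. It exists because a compactly supported function with zero integral on the connected surface $\{|x_1|<1\}$ is the divergence of a compactly supported field. For $R\geq1$, let $Y=x_1\partial_{x_1}-RY_0$ on $\{|x_1|\leq R\}$ and $Y=0$ elsewhere. Then $|Y|+|DY|\leq CR$, and $\dv Y=1-R\dv Y_0$ on $\{|x_1|<R\}$. By (\ref{eqfv}) and (\ref{eqlocal}), the integral $I(R)$ of $\chi^2$ over $M_n\cap\{|x_1|\leq R\}$ satisfies $I(R)\leq CR+CR\sqrt{I(R)}$. Therefore
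\begin{equation}\label{eqarea}
\mbox{Area}\big(M_n\cap\{|x_1|\leq R,\ |x_3|\leq h/2\}\big)\leq CR^2.
\end{equation}

{\it Many sections stay bounded.} For $R\geq2$, let $J_n$ be the set of heights in $[-h/4,h/4]$ at which the section of $M_n$ reaches $\{|x_1|\geq R\}$. It contains the finitely many heights of ends in this interval. Each of the other sections is connected and meets $D_n$. So along a section with height in $J_n$, the integral of $ds/|x_1|$ over the part in $U=\{1\leq|x_1|\leq R,\ |x_3|\leq h/4\}$ is at least $\log R$. By the coarea formula, (\ref{eqsigma}) and a dyadic summation of (\ref{eqarea}),
\[
|J_n|\log R\leq\int_{M_n\cap U}\frac{\sigma}{|x_1|}\,dS\leq C\left(\int_{M_n\cap U}\frac{dS}{x_1^2}\right)^{1/2}\leq C\sqrt{\log R}.
\]
Fix $R$ so large that $|J_n|\leq h/4$ for all $n$. The heights in $[-h/4,h/4]$ that lie outside $J_n$ for infinitely many $n$ then form a set of measure at least $h/4$.

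\smallskip
{\it Passing to the limit.} The curvatures of the $M_n$ are uniformly bounded on compact subsets of the slab $\{|x_3|<h/2\}$. Otherwise item~{\it (i)} of Lemma~\ref{lemhel} would produce a helicoidal limit, whose area growth is incompatible with (\ref{eqarea}) and the monotonicity formula. So a subsequence converges smoothly in this slab, with locally finite multiplicity, to a properly embedded minimal surface $M_\infty$.

By Sard's theorem and the previous step applied to this subsequence, there is a regular value $t^*$ of $x_3|_{M_\infty}$ that lies in $[-h/4,h/4]-J_n$ for infinitely many $n$. For these $n$, the section of $M_n$ at height $t^*$ is a Jordan curve in $\{|x_1|\leq R\}$. Along a subsequence, these curves converge smoothly as coverings of one closed component of $M_\infty\cap\{x_3=t^*\}$. The coverings have degree one, because the curves are connected and embedded in an annular neighborhood of that component. The function $\sigma$ has a positive limit there, and $dy=\sigma\,ds$. Hence, after translations of $y$, the curves parametrized by $y$ converge in $C^\infty$ to an embedding of $\R/\tau\Z$. It follows that the corresponding functions $\phi_y$ converge uniformly. Horizontal translations act on $\zeta$ by M\"obius transformations and do not change $\phi$. So Proposition~\ref{propest} holds with $t_n=x_3(p_n)+t^*$. \hfill$\Box$

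\section{The proof of Theorem~\ref{thm1}.}\label{secproof}
Normalize $M$ as in Proposition~\ref{propstructure}. Apply Proposition~\ref{propest} to $M$ and to its reflection in a horizontal plane. This gives a constant $C$ and heights $t_n^+\to+\infty$, $t_n^-\to-\infty$ at which $u\leq C$. By item~{\it 1} of Proposition~\ref{propsub} and the maximum principle on the compact annuli $\{t_n^-\leq t\leq t_n^+\}\subset\oM$, we have $u\leq C$ everywhere. A bounded subharmonic function on $\oM=\C/i\tau\Z$ is constant. By item~{\it 2} the constant is zero, and by item~{\it 3} all the sections are circles. Proposition~\ref{propcircles} now shows that $\wM$ is a standard example, and $H$ is the period at its ends by Proposition~\ref{propstructure}. \hfill$\Box$

{\small
\begin{thebibliography}{99}
\bibitem{an} B. Andrews, Noncollapsing in mean-convex mean curvature flow, Geom. Topol. 16 (2012).
\bibitem{br} S. Brendle, Embedded minimal tori in $S^3$ and the Lawson conjecture, Acta Math. 211 (2013).
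\bibitem{chm} M. Callahan, D. Hoffman and W. H. Meeks III, The structure of singly-periodic minimal surfaces, Invent. Math. 99 (1990).
\bibitem{cm1} T. H. Colding and W. P. Minicozzi II, The space of embedded minimal surfaces of fixed genus in a 3-manifold I, Ann. of Math. 160 (2004).
\bibitem{cm4} T. H. Colding and W. P. Minicozzi II, The space of embedded minimal surfaces of fixed genus in a 3-manifold IV, Ann. of Math. 160 (2004).
\bibitem{cmcy} T. H. Colding and W. P. Minicozzi II, The Calabi--Yau conjectures for embedded surfaces, Ann. of Math. 167 (2008).
\bibitem{ckmr} P. Collin, R. Kusner, W. H. Meeks III and H. Rosenberg, The topology, geometry and conformal structure of properly embedded minimal surfaces, J. Differential Geom. 67 (2004).
\bibitem{fc} D. Fischer-Colbrie, On complete minimal surfaces with finite Morse index in three manifolds, Invent. Math. 82 (1985).
\bibitem{hm} D. Hoffman and W. H. Meeks III, The strong halfspace theorem for minimal surfaces, Invent. Math. 101 (1990).
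\bibitem{ka} H. Karcher, Embedded minimal surfaces derived from Scherk's examples, Manuscripta Math. 62 (1988).
\bibitem{kn} H. Kneser, Neuer Beweis des Vierscheitelsatzes, Christiaan Huygens 2 (1922/23).
\bibitem{lo} R. Langevin and J. O'Hara, Conformally invariant energies of knots, J. Inst. Math. Jussieu 4 (2005).
\bibitem{ma} L. Mazet, Adding one handle to half-plane layers, arXiv:math/0605674.
\bibitem{mrt} L. Mazet, M. M. Rodr\'\i guez and M. Traizet, Saddle towers with infinitely many ends, Indiana Univ. Math. J. 56 (2007).
\bibitem{mpr98} W. H. Meeks III, J. P\'erez and A. Ros, Uniqueness of the Riemann minimal examples, Invent. Math. 133 (1998).
\bibitem{mpr04} W. H. Meeks III, J. P\'erez and A. Ros, The geometry of minimal surfaces of finite genus I, J. Differential Geom. 66 (2004).
\bibitem{mpr15} W. H. Meeks III, J. P\'erez and A. Ros, Properly embedded minimal planar domains, Ann. of Math. 181 (2015).
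\bibitem{mpr18} W. H. Meeks III, J. P\'erez and A. Ros, The local picture theorem on the scale of topology, J. Differential Geom. 109 (2018); arXiv:1505.06761.
\bibitem{mprcy} W. H. Meeks III, J. P\'erez and A. Ros, The embedded Calabi--Yau conjecture for finite genus, arXiv:1806.03104.
\bibitem{mr89} W. H. Meeks III and H. Rosenberg, The global theory of doubly periodic minimal surfaces, Invent. Math. 97 (1989).
\bibitem{mr90} W. H. Meeks III and H. Rosenberg, The maximum principle at infinity for minimal surfaces in flat three manifolds, Comment. Math. Helv. 65 (1990).
\bibitem{mr93} W. H. Meeks III and H. Rosenberg, The geometry of periodic minimal surfaces, Comment. Math. Helv. 68 (1993).
\bibitem{mr05} W. H. Meeks III and H. Rosenberg, The uniqueness of the helicoid, Ann. of Math. 161 (2005).
\bibitem{my} W. H. Meeks III and S.-T. Yau, The existence of embedded minimal surfaces and the problem of uniqueness, Math. Z. 179 (1982).
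\bibitem{pe} J. P\'erez, Minimal surfaces of finite genus: classification, dynamics and laminations, arXiv:2510.12319.
\bibitem{prt} J. P\'erez, M. M. Rodr\'\i guez and M. Traizet, The classification of doubly periodic minimal tori with parallel ends, J. Differential Geom. 69 (2005); arXiv:math/0501507.
\bibitem{pr} J. P\'erez and A. Ros, Some uniqueness and nonexistence theorems for embedded minimal surfaces, Math. Ann. 295 (1993).
\bibitem{pt} J. P\'erez and M. Traizet, The classification of singly periodic minimal surfaces with genus zero and Scherk-type ends, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{ro} M. M. Rodr\'\i guez, Minimal surfaces with genus zero, arXiv:math/0611922.
\bibitem{sh} M. Shiffman, On surfaces of stationary area bounded by two circles, or convex curves, in parallel planes, Ann. of Math. 63 (1956).
\end{thebibliography}}

\end{document}
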